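\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\rO}{\mathrm{O}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
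\newcommand{\cC}{\mathcal{C}}

\begin{document}

\title{Local spectral gap without algebraic entries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a countable dense subgroup of $\Sp_{2n}(\R)$, $n \geq 2$, acts by translation with local spectral gap as soon as it contains a transvection and a non-central involution which commute. In particular, this holds for every countable non-discrete subgroup containing $\Sp_{2n}(\Z)$. We obtain the same conclusion for analogous subgroups of indefinite orthogonal groups, and for $\SL_n(A)$, where $n \geq 3$ and $A \neq \Z$ is any countable unital subring of $\R$. No algebraicity or Diophantine condition is imposed. These results follow from an elementary automatic continuity theorem, valid in arbitrary unitary representations.
\end{abstract}

\maketitle

\section{Introduction}

This paper establishes local spectral gap for dense subgroups of simple Lie groups whose generators are allowed to have arbitrary real entries. We start with the definition from \cite{BISG17}, in the case of translation actions.

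\begin{definition}
Let $G$ be a connected simple Lie group with its Haar measure and let $\Gamma < G$ be a countable dense subgroup. The left translation action $\Gamma \curvearrowright G$ has \emph{local spectral gap} if, for every measurable set $B \subset G$ with compact closure and non-empty interior, there are a finite set $S \subset \Gamma$ and a constant $\kappa > 0$ such that
\begin{equation} \label{gap}
\|F\|_{2,B} \leq \kappa \sum_{\gamma \in S} \| \gamma \cdot F - F \|_{2,B}
\end{equation}
for all $F \in \rL^2(G)$ with $\int_B F = 0$. Here $(\gamma \cdot F)(x)=F(\gamma^{-1}x)$ and $\|F\|_{2,B}=\|\mathbf{1}_B F\|_2$.
\end{definition}

This property is equivalent to strong ergodicity \cite[Theorem 7.1]{BISG17}. Marrakchi \cite{Ma18} extended the equivalence, for a suitable set $B$, to all ergodic measure preserving actions. The difficulty is to decide which actions have these properties. Boutonnet, Ioana and Salehi Golsefidy \cite[Theorem A]{BISG17} proved local spectral gap when $\Ad(\Gamma)$ has algebraic entries in some basis, following Bourgain and Gamburd \cite{BG08} and Benoist and de Saxc\'e \cite{BdS16} in the compact case. Whether this assumption can be dropped is a central open problem. To our knowledge, in all previous examples the gap comes either from a subgroup with algebraic entries, or from a discrete embedding into a product of groups, as in \cite[Proposition G]{Io17} and in the recent work of Machado and Yifrach \cite{MY26}.

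Our main result removes the assumption for all dense subgroups which contain two fixed commuting matrices. By a \emph{long root element} of a symplectic group we mean a non-trivial transvection. In an orthogonal group we mean a map $z \mapsto z+\langle f,z \rangle e-\langle e,z \rangle f$, where $e$ and $f$ span a totally isotropic plane.

\begin{letterthm} \label{main}
Suppose that we are in one of the following two situations:
\begin{enumerate}
\item $G=\Sp_{2n}(\R)$ with $n \geq 2$, and $h \in G$ is a non-central involution.
\item $G=\SO^0(p,q)$ with $p,q \geq 2$ and $p+q \geq 5$, and $h \in \rO(p,q)$ is a reflection.
\end{enumerate}
Let $t \in G$ be a long root element which commutes with $h$. Then $\Gamma \curvearrowright G$ has local spectral gap for every countable dense subgroup $\Gamma < G$ which contains $t$ and is normalized by $h$.
\end{letterthm}

The group $\langle t,h \rangle \cong \Z \times \Z/2\Z$ is discrete and abelian, and the remaining generators of $\Gamma$ are unconstrained. For instance, Theorem \ref{main} applies to every countable non-discrete overgroup of $\Sp_{2n}(\Z)$ (Corollary \ref{overgroups}). For almost every choice of the remaining generators, $\Gamma$ has no dense subgroup with algebraic entries (Proposition \ref{generic}). Our second result concerns all split groups of higher rank.

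\begin{letterthm} \label{split}
Let $G$ be the identity component of the group of real points of a split simple algebraic group of rank at least $2$. Fix a maximal split torus, and let $\Gamma < G$ be a countable subgroup which meets each root subgroup in a dense subgroup. Then $\Gamma \curvearrowright G$ has local spectral gap. In particular, $\SL_n(A) \curvearrowright \SL_n(\R)$ has local spectral gap for every $n \geq 3$ and every countable unital subring $A \neq \Z$ of $\R$.
\end{letterthm}

The new case is that of rings such as $A=\Z[x]$ with $x$ transcendental, possibly a Liouville number. It is excluded both in \cite{BISG17} and in the rigidity theorem \cite[Theorem 4.4]{VV22}, where $A$ has to contain an algebraic number outside $\Z$.

Both theorems come from a single criterion. For $d \geq 1$, let $V_d$ be the space of real homogeneous polynomials of degree $d$ in $X$ and $Y$, and put $H_d=V_d \rtimes \SL_2(\R)$. The two unipotent one-parameter subgroups of $\SL_2(\R)$ act on $V_d$ by the substitutions
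\[ u_+(r) : (X,Y) \mapsto (X,Y+rX), \qquad u_-(s) : (X,Y) \mapsto (X+sY,Y). \]
We say that a subgroup $\Gamma < G$ satisfies \emph{condition} (U) if there are $d \geq 1$ and a continuous homomorphism $\varphi : H_d \to G$, non-trivial on the line $\R X^d$, such that $\varphi^{-1}(\Gamma)$ contains a non-zero multiple of $X^d$ and meets each of $u_+(\R)$ and $u_-(\R)$ in a dense subgroup.

\begin{letterthm} \label{criterion}
Let $G$ be a connected simple Lie group and let $\Gamma < G$ be a countable dense subgroup which satisfies condition $\mathrm{(U)}$. Then $\Gamma \curvearrowright G$ has local spectral gap.
\end{letterthm}

The proof does not use the Bourgain--Gamburd method. It descends from the proofs of relative property (T) by Burger \cite{Bu91}, Shalom \cite{Sh99} and Kassabov \cite{Ka07}, which study a spectral measure by ping-pong on the dual of a module over a ring. Those arguments need almost invariance under elementary matrices with entry $1$, and this is lost when a function on $G$ is multiplied by a cutoff. Our new input is a ping-pong argument which uses only elements close to the identity. The passage from Theorem \ref{criterion} to Theorem \ref{main} rests on the identities with constants of symplectic and orthogonal groups \cite{GM80, To85}. The idea of using such identities to extract root elements is due to Stepanov \cite{St12}; we give the computations that we need in full.

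We do not settle the general problem. Condition (U) cannot hold in compact groups or in $\SL_2(\R)$, and the question remains open even for almost every pair in $\mathrm{SU}(2)$ (see \cite{PS26}).

Consequences for the Banach--Ruziewicz problem and for orbit equivalence are given in the last section.

\section{Automatic continuity in arbitrary unitary representations}

This section contains the analytic part of the argument. All representations are unitary and strongly continuous. We write $\ee(x)=\exp(2\pi i x)$, and $|x|_\T$ denotes the distance from $x \in \R$ to $\Z$. The following theorem says that asymptotic equicontinuity along $\Gamma$ forces equicontinuity along $G$.

\begin{thm} \label{automatic}
Let $G$ be a connected simple Lie group and let $\Gamma < G$ be a dense subgroup which satisfies condition $\mathrm{(U)}$. For $k \geq 1$, let $\sigma_k$ be a representation of $G$ and let $f_k$ be a vector of $\sigma_k$, with $\sup_k \|f_k\| < \infty$. Put
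\[ D(g)=\limsup_k \| \sigma_k(g)f_k-f_k \|. \]
Suppose that $D(\gamma) \to 0$ when $\gamma \in \Gamma$ tends to $1$ in $G$. Then
\[ \lim_{g \to 1} \; \sup_k \| \sigma_k(g)f_k-f_k \| = 0. \]
\end{thm}

It will be deduced from an inequality for the group $H_d$. The important feature is that $N$ does not depend on $r$ and $s$, and that $L$ does not depend on $v$.

\begin{prop} \label{inequality}
Let $d \geq 1$ and $0<\delta \leq \frac14$. There are integers $N,Q \geq 1$ with the following property. Let $r,s \in \R$ be such that $\lambda=Q^2(rs)^d$ satisfies $0<|\lambda|<1$, and let $L \geq 1/|\lambda|$ be an integer. Then for every representation $\sigma$ of $H_d$, every vector $f$ with $\|f\| \leq 1$ and every $v \in \R X^d$, we have
\begin{align*}
\sup_{|\tau| \leq \delta} \| \sigma(\tau v)f-f \|^2 \leq 27\delta &+ 8N \big( \|\sigma(u_+(r))f-f\| + \|\sigma(u_-(s))f-f\| \big) \\
&+ \frac{L^3}{4\delta^2} \| \sigma(v)f-f \|^2 .
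\end{align*}
\end{prop}

The integers $N$ and $Q$ come from the next lemma, a standard form of Weyl's equidistribution theorem. We include a proof.

\begin{lem} \label{weyl}
Let $d \geq 1$ and $0<\delta \leq \frac14$. There are integers $N,Q \geq 1$ such that the following holds. If $P$ is a real polynomial of degree at most $d$ whose coefficient $\theta$ in degree $d$ satisfies $|Q\theta|_\T \geq \delta$, then
\[ \# \{ M \in \{1,\dots,N\} : |P(M)|_\T < \delta \} \leq 3\delta N. \]
\end{lem}

\begin{proof}
Write $\mathbb{E}_M$ for the average over $M \in \{1,\dots,N\}$. We first prove, by induction on $d$, that for every $\varepsilon>0$ there is an integer $K$ such that for all $N$ and all $P$ of degree at most $d$,
\begin{equation} \label{inverse}
|\mathbb{E}_M \, \ee(P(M))| \geq \varepsilon \quad \Longrightarrow \quad |q\theta|_\T \leq K/N \ \text{ for some } q \in \{1,\dots,K\}.
\end{equation}
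For $d=1$, this is the bound for a geometric sum. Let $d \geq 2$ and $H=\lceil 8/\varepsilon^2 \rceil$. By taking $K \geq 4H/\varepsilon$, we may assume that $N \geq 4H/\varepsilon$. Replacing $M$ by $M+j$ with $1 \leq j \leq H$ changes the average by at most $2H/N \leq \varepsilon/2$. Averaging over $j$ and using the Cauchy--Schwarz inequality, we get
\[ \frac{\varepsilon^2}{4} \leq \frac1H + \max_{j \neq j'} \big| \mathbb{E}_M \, \ee\big(P(M+j)-P(M+j')\big) \big|. \]
So the maximum is at least $\varepsilon^2/8$. The polynomial $P(M+j)-P(M+j')$ has degree at most $d-1$, and its coefficient in degree $d-1$ is $d(j-j')\theta$. The induction hypothesis now gives \eqref{inverse}.

Choose a real trigonometric polynomial $\Phi(x)=\sum_{|m| \leq m_0} c_m \ee(mx)$ which dominates the indicator function of $\{|x|_\T<\delta\}$ and has $c_0 \leq 5\delta/2$. Let $K$ be given by \eqref{inverse} for $\varepsilon=\delta/(2\sum_m |c_m|)$. Put $Q=(Km_0)!$ and take $N>QK/\delta$. If the conclusion fails for $P$, then $\mathbb{E}_M \Phi(P(M))>3\delta$, so $|\mathbb{E}_M \, \ee(mP(M))| \geq \varepsilon$ for some $m$ with $0<|m| \leq m_0$. Hence $|qm\theta|_\T \leq K/N$ for some $q \in \{1,\dots,K\}$. Since $qm$ divides $Q$, we obtain $|Q\theta|_\T \leq QK/N<\delta$, a contradiction.
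\end{proof}

\begin{proof}[Proof of Proposition \ref{inequality}]
Let $N$ and $Q$ be as in Lemma \ref{weyl}. Write $v=cX^d$ and define vectors of $V_d$ by
\[ v_{2i}=\lambda^i c X^d, \qquad v_{2i+1}=\lambda^i Q s^d c Y^d \qquad (i \geq 0). \]
For $j \geq 1$, put $\gamma_j=u_-(s)$ if $j$ is odd and $\gamma_j=u_+(r)$ if $j$ is even. Then $\gamma_j$ fixes $v_i$ whenever $i \equiv j \pmod 2$. Moreover, $M \mapsto \gamma_j^M v_{j-1}$ is a polynomial map of degree at most $d$, whose coefficient in degree $d$ is $v_j/Q$.

Let $\mu$ be the spectral measure of $f$ on the dual space $V_d^*$, so that
\[ \langle \sigma(w)f,f \rangle=\int \ee(\xi(w)) \, \rd\mu(\xi) \qquad (w \in V_d). \]
Say that an index $j \geq 0$ is \emph{active} for $\xi \in V_d^*$ if $|\ell \xi(v_j)|_\T \geq \delta$ for some $\ell \in \{1,\dots,L\}$. Let $A_0$, $A_1$ and $A_2$ be the Borel sets of those $\xi$ whose smallest active index exists and is, respectively, zero, odd, and even but non-zero.

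We first check that
\begin{equation} \label{cover}
\{ \xi : |\xi(v)|>1/2 \} \subset A_0 \cup A_1 \cup A_2.
\end{equation}
If $|\xi(v)|>1/2$, there is $i$ such that $y=|\xi(v_{2i})|=|\lambda|^i|\xi(v)|$ lies in $(|\lambda|/2,1/2]$. Then $\ell=\lfloor 1/(2y) \rfloor$ satisfies $1 \leq \ell \leq L$ and $1/4<\ell y \leq 1/2$. So $2i$ is active.

Next, we have $|\ee(x)-1| \geq 4|x|_\T$ and $\|\sigma(\ell v)f-f\| \leq \ell \|\sigma(v)f-f\|$. By Chebyshev's inequality and a sum over $\ell$,
\begin{equation} \label{A0}
\mu(A_0) \leq \frac{L^3}{16\delta^2} \|\sigma(v)f-f\|^2.
\end{equation}

Now fix $a \in \{1,2\}$ and put $\gamma=\gamma_a$. We claim that for every $\xi \in V_d^*$,
\begin{equation} \label{count}
\# \{ M \in \{1,\dots,N\} : \xi \circ \gamma^M \in A_a \} \leq 3\delta N.
\end{equation}
Indeed, $\xi$ and $\xi \circ \gamma^M$ have the same active indices of the parity of $a$. If there is none, or if the smallest one is $0$, the set in \eqref{count} is empty. Otherwise let $j \geq 1$ be the smallest one, and choose $\ell \leq L$ with $|\ell\xi(v_j)|_\T \geq \delta$. If $\xi \circ \gamma^M \in A_a$, then $j$ is the smallest active index of $\xi \circ \gamma^M$. Thus $j-1$ is not active for it, and so
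\[ P(M):=\ell \, \xi(\gamma^M v_{j-1}) \quad \text{satisfies} \quad |P(M)|_\T<\delta. \]
As $\gamma=\gamma_j$, the function $P$ is a polynomial of degree at most $d$, and its coefficient in degree $d$ is $\theta=\ell\xi(v_j)/Q$. Since $|Q\theta|_\T \geq \delta$, Lemma \ref{weyl} proves \eqref{count}.

The image of $\mu$ under $\xi \mapsto \xi \circ \gamma^M$ is the spectral measure of $\sigma(\gamma^{-M})f$. On any Borel set, it differs from $\mu$ by at most
\[ 2\|\sigma(\gamma^{-M})f-f\| \leq 2M \|\sigma(\gamma)f-f\|. \]
We average over $M \in \{1,\dots,N\}$ and use \eqref{count} to obtain
\begin{equation} \label{Aa}
\mu(A_a) \leq 3\delta+2N\|\sigma(\gamma_a)f-f\| \qquad (a=1,2).
\end{equation}

Finally, if $|\tau| \leq \delta$ and $|\xi(v)| \leq 1/2$, then $|\ee(\tau\xi(v))-1|^2 \leq \pi^2\delta^2 \leq 3\delta$. Hence, by \eqref{cover},
\[ \|\sigma(\tau v)f-f\|^2 \leq 3\delta+4\big(\mu(A_0)+\mu(A_1)+\mu(A_2)\big), \]
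and we conclude with \eqref{A0} and \eqref{Aa}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{automatic}]
We may assume that $\|f_k\| \leq 1$. Let $\varphi : H_d \to G$ be as in (U) and put $\Delta=\varphi^{-1}(\Gamma)$. The additive group $\Delta \cap V_d$ is invariant under $\Delta \cap \SL_2(\R)$, and
\[ (u_+(r)-1)^d(u_-(s)-1)^dX^d=(d!)^2(rs)^dX^d. \]
Therefore $\Delta$ contains arbitrarily small non-zero multiples of $X^d$. Write $\varphi(\tau X^d)=\exp(\tau Z)$, where $Z$ is a non-zero element of the Lie algebra $\mathfrak{g}$ of $G$.

Fix $0<\delta \leq \frac14$ and let $N,Q$ be given by Proposition \ref{inequality}. First choose non-zero $r,s$ with $u_+(r),u_-(s) \in \Delta$, so small that $|Q^2(rs)^d|<1$ and
\[ 8N\big( D(\varphi(u_+(r)))+D(\varphi(u_-(s))) \big) \leq \delta. \]
Then fix $L$ as in the proposition. Lastly, choose a non-zero $v \in \Delta \cap \R X^d$ so small that $L^3D(\varphi(v))^2 \leq 4\delta^3$. Applying the proposition to $\sigma_k \circ \varphi$, we get, for all large $k$,
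\[ \sup_{|\tau| \leq \delta} \|\sigma_k(\varphi(\tau v))f_k-f_k\|^2 \leq 30\delta. \]
Since $\delta$ is arbitrary and each $\sigma_k$ is continuous, this shows that
\begin{equation} \label{line}
\lim_{\tau \to 0} \; \sup_k \|\sigma_k(\exp(\tau Z))f_k-f_k\|=0.
\end{equation}

For $\gamma \in \Gamma$, the sequence $(\sigma_k(\gamma^{-1})f_k)_k$ also satisfies the hypothesis of the theorem. Hence \eqref{line} holds with $\Ad(\gamma)Z$ in place of $Z$. As $\Gamma$ is dense, the span of $\Ad(\Gamma)Z$ is a non-zero ideal of $\mathfrak{g}$, so it equals $\mathfrak{g}$. We thus have a basis $Z_1,\dots,Z_m$ of $\mathfrak{g}$ whose elements all satisfy \eqref{line}. The map $(\tau_1,\dots,\tau_m) \mapsto \exp(\tau_1Z_1)\cdots\exp(\tau_mZ_m)$ is a local diffeomorphism at $0$, and the theorem follows from the triangle inequality.
\end{proof}

\section{Applications}

We begin with the criterion for local spectral gap.

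\begin{proof}[Proof of Theorem \ref{criterion}]
Suppose that \eqref{gap} fails for some $B$ and for all $S$ and $\kappa$. Since $\Gamma$ is countable, there are $F_k \in \rL^2(G)$ such that
\[ \textstyle \int_B F_k=0, \qquad \|F_k\|_{2,B}=1, \qquad \lim_k \|\gamma \cdot F_k-F_k\|_{2,B}=0 \quad (\gamma \in \Gamma). \]
For $g,\gamma \in \Gamma$, we have $\|F_k\|_{2,gB}=\|g^{-1} \cdot F_k\|_{2,B} \to 1$ and
\[ \|\gamma \cdot F_k-F_k\|_{2,gB}=\|g^{-1}\gamma \cdot F_k-g^{-1} \cdot F_k\|_{2,B} \to 0. \]
Every compact set $K \subset G$ is covered by finitely many sets $gB$ with $g \in \Gamma$. Hence $\sup_k \|F_k\|_{2,K}<\infty$ and $\|\gamma \cdot F_k-F_k\|_{2,K} \to 0$ for all $\gamma \in \Gamma$.

Let $\psi \in C_c(G)$ and put $f_k=\psi F_k$. Then
\[ \gamma \cdot f_k-f_k=(\gamma \cdot \psi)(\gamma \cdot F_k-F_k)+(\gamma \cdot \psi-\psi)F_k. \]
So there is a constant $C$ such that $\limsup_k \|\gamma \cdot f_k-f_k\|_2 \leq C\|\gamma \cdot \psi-\psi\|_\infty$ for all $\gamma \in \Gamma$ in a fixed compact neighborhood of $1$. Theorem \ref{automatic}, applied to the left regular representation, gives $\sup_k \|g \cdot f_k-f_k\|_2 \to 0$ as $g \to 1$. The functions $f_k$ are bounded in $\rL^2(G)$ and are supported in a fixed compact set. By the Kolmogorov--Riesz theorem, they form a relatively compact subset of $\rL^2(G)$.

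Since $\psi$ is arbitrary, a subsequence of $(F_k)$ converges in $\rL^2_{\mathrm{loc}}(G)$ to some function $F$. It is $\Gamma$-invariant, hence constant because $\Gamma$ is dense. But $\int_B F=0$ and $\|F\|_{2,B}=1$, which is absurd.
\end{proof}

For split groups, condition (U) can be read off the root system.

\begin{proof}[Proof of Theorem \ref{split}]
The root subgroups generate $G$, so $\Gamma$ is dense. Let $\beta$ be the highest root and let $\alpha$ be a simple root with $d=\langle \beta,\alpha^\vee \rangle \geq 1$. Put $V=\bigoplus_{i=0}^d \mathfrak{g}_{\beta-i\alpha}$. This is an irreducible module for the copy of $\mathfrak{sl}_2(\R)$ attached to $\alpha$, with highest weight line $\mathfrak{g}_\beta$. As the rank is at least $2$, there is a simple root $\alpha' \neq \alpha$. Its coefficient in $2\beta-(i+j)\alpha$ is twice its positive coefficient in $\beta$, so $2\beta-(i+j)\alpha$ is neither a root nor zero. Hence $V$ is abelian.

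The exponential map on $V$ and the homomorphism $\SL_2(\R) \to G$ attached to $\alpha$ therefore define a homomorphism $H_d \to G$. It sends $u_+(\R)$, $u_-(\R)$ and $\R X^d$ onto the root subgroups of $\alpha$, $-\alpha$ and $\beta$. So (U) holds and Theorem \ref{criterion} applies. For the last assertion, note that $A$ contains an element of $(0,1)$ together with its powers, so that $A$ is dense in $\R$.
\end{proof}

In the situation of Theorem \ref{main}, the unipotent subgroups required by (U) are not given. They have to be produced from $t$ and $h$.

\begin{proof}[Proof of Theorem \ref{main} in case $(1)$]
Let $(W,\omega)$ be the underlying symplectic space. We identify $\Sym^2W$ with $\mathfrak{sp}(W)$, equivariantly, by letting the product $ab$ act as
\[ z \mapsto \omega(a,z)b+\omega(b,z)a. \]
If $P \subset W$ is totally isotropic, then any two operators in $\Sym^2P$ have product zero. Put
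\[ \cT=\{ w \in W : \exp(w^2) \in \Gamma \}. \]
This set is invariant under $\Gamma$ and under $h$. We have $t=\exp(\pm a_0^2)$ for some non-zero $a_0 \in \cT$. Since $\cT$ contains $\Gamma a_0$, it is dense in $W$.

The eigenspaces $W_+$ and $W_-$ of $h$ are non-zero, symplectic and mutually orthogonal. As $h$ commutes with $t$, we have $ha_0=\pm a_0$. After replacing $h$ by $-h$ if necessary, we may assume that $a_0 \in W_+$. For $w=w_++w_- \in \cT$, the span of $w_+$ and $w_-$ is totally isotropic. Multiplying $\exp(w^2)$ by $\exp((hw)^2)^{\mp 1}$, we obtain
\begin{equation} \label{identity}
\exp(4w_+w_-) \in \Gamma \qquad \text{and} \qquad \exp(2w_+^2+2w_-^2) \in \Gamma.
\end{equation}

\emph{Step 1: $\cT \cap W_\pm$ is dense in $W_\pm$.} Let $a \in \cT \cap W_+$ be non-zero. For every $w \in \cT$, we have
\[ \exp(4w_+w_-)a=a+4\omega(w_+,a)w_- \in \cT. \]
Hence the set $Z_a=\{ z \in W_- : a+z \in \cT \}$ is dense in $W_-$. For $z \in Z_a$, we apply \eqref{identity} to $a+z$ and use that $\exp(a^2) \in \Gamma$. This gives
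\begin{equation} \label{Za}
\exp(4az) \in \Gamma \qquad \text{and} \qquad \exp(2z^2) \in \Gamma.
\end{equation}
Thus $\cT \cap W_-$ contains $\sqrt2\,Z_a$, which is dense in $W_-$. In particular it contains a non-zero vector, and the same argument with $W_+$ and $W_-$ exchanged shows that $\cT \cap W_+$ is dense in $W_+$.

\emph{Step 2: if $a \in \cT \cap W_+$ and $b \in \cT \cap W_-$ are non-zero, then $\Gamma$ meets $\exp(\R ab)$ in a dense subgroup.} Take $z \in Z_a$ and put $z'=\exp(b^2)z=z+2\omega(b,z)b$. By \eqref{Za}, the element $\exp(4az)$ is in $\Gamma$. So is its conjugate $\exp(4az')$ by $\exp(b^2)$. We have $[az,az']=\omega(z,z')a^2$, and $a^2$ commutes with both $az$ and $az'$. Hence, for some $c \in \R$,
\[ g:=\exp(4az')\exp(-4az)=\exp(8\omega(b,z)\,ab)\exp(ca^2) \in \Gamma. \]
The two factors on the right commute. Conjugation by $h$ inverts the first and fixes the second. Therefore
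\[ g\,hg^{-1}h^{-1}=\exp(16\omega(b,z)\,ab) \in \Gamma. \]
Since $Z_a$ is dense in $W_-$, the numbers $\omega(b,z)$ are dense in $\R$.

\emph{Step 3: condition} (U). By Step 1, there are $a,a' \in \cT \cap W_+$ and $b,b' \in \cT \cap W_-$ with $\omega(a,a') \neq 0$ and $\omega(b,b') \neq 0$. The planes $P=\R a+\R b$ and $P'=\R a'+\R b'$ are totally isotropic and in duality. We embed $\SL(P)$ into $G$ by letting it act on $P'$ by duality and trivially on $(P+P')^\perp$. The operators $ab'$ and $a'b$ preserve $P$ and $P'$ and vanish on $(P+P')^\perp$. On $P$, they are given by
\[ ab' : \ a \mapsto 0, \ \ b \mapsto \omega(b',b)a, \qquad\qquad a'b : \ a \mapsto \omega(a',a)b, \ \ b \mapsto 0. \]
Identify $\Sym^2P$ with $V_2$ by $X=a$ and $Y=b$. The exponential map on $\Sym^2P$ and the embedding of $\SL(P)$ define a homomorphism $\varphi : H_2 \to G$ with
\[ \varphi(u_+(\R))=\exp(\R ab'), \qquad \varphi(u_-(\R))=\exp(\R a'b), \qquad \varphi(X^2)=\exp(a^2) \in \Gamma. \]
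By Step 2, condition (U) holds, and we conclude by Theorem \ref{criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} in case $(2)$]
Let $E$ be the underlying quadratic space. After multiplying the form by a non-zero scalar, we may assume that $h$ is the reflection along a vector $u$ with $\langle u,u \rangle=1$. Put $U=u^\perp$. We identify $\Lambda^2E$ with $\mathfrak{so}(E)$ by $(a \wedge b)(z)=\langle b,z \rangle a-\langle a,z \rangle b$, so that $[\beta,a \wedge b]=\beta(a) \wedge b+a \wedge \beta(b)$. In particular, $w \wedge w^\perp$ is an abelian subalgebra whenever $w$ is isotropic.

Let $\cS$ be the set of all $\beta=e \wedge f$ such that $e$ and $f$ span a totally isotropic plane $\Pi_\beta$ and $\exp(\beta) \in \Gamma$. It is invariant under conjugation by $\Gamma$ and by $h$. Put
\[ \cS_U=\{ \beta \in \cS : \Pi_\beta \subset U \}, \qquad \cN=\{ w \in U : \langle w,w \rangle=0, \ \exp(w \wedge u) \in \Gamma \}. \]
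Write $t=\exp(\beta_0)$. The plane $\Pi_{\beta_0}$ is invariant under $h$ and does not contain $u$, so $\beta_0 \in \cS_U$. Consequently $U$ has Witt index at least $2$, and the cone $\cC$ of non-zero isotropic vectors of $U$ is a single orbit of $\SO^0(U)$. We will use four facts.

(a) \emph{If $\beta \in \cS$, then $2\beta(u) \in \cN$.} The vector $w=\beta(u)$ lies in $\Pi_\beta \cap U$. If $w \neq 0$, we can write $\beta=w \wedge y$ with $y \perp w$, and then $\langle y,u \rangle=1$. The element $h\beta h^{-1}=w \wedge hy$ commutes with $\beta$, and $\beta-h\beta h^{-1}=2w \wedge u$. Thus $\exp(2w \wedge u) \in \Gamma$.

It follows that $\cN \cap \cC$ is dense in $\cC$. Indeed, the set $\{ 2(g\beta_0g^{-1})(u) : g \in G \}$ is contained in $\cC \cup \{0\}$ and is invariant under $\SO^0(U)$. It is not reduced to $\{0\}$, because $G$ acts irreducibly on $E$. So it contains $\cC$, and it remains to use the density of $\Gamma$.

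(b) \emph{If $\beta \in \cS_U$ and $w \in \cN$, then $2\beta(w) \in \cN$.} Let $g=\exp(w \wedge u) \in \Gamma$. Then $g^{-1}u=u-w$. Also $g$ fixes $\beta(w)$, which is orthogonal to both $w$ and $u$. Hence $(g\beta g^{-1})(u)=-\beta(w)$. Now apply (a), together with $\cN=-\cN$.

(c) \emph{If $w,w' \in \cN$ are orthogonal and linearly independent, then $w \wedge w' \in \cS_U$.} We have $[w' \wedge u,w \wedge u]=w \wedge w'$, and this element commutes with $w \wedge u$ and $w' \wedge u$. So $\exp(w \wedge w')$ is a commutator of two elements of $\Gamma$.

(d) \emph{If $\beta \in \cS_U$, then $\beta(\cN)$ is dense in $\Pi_\beta$, and for every non-zero $a \in \beta(\cN)$ the group $\Gamma$ meets $\exp(\R\, a \wedge u)$ in a dense subgroup.} Choose a totally isotropic plane of $U$ in duality with $\Pi_\beta$. The operator $\beta$ maps it onto $\Pi_\beta$, and the first assertion follows from the density of $\cN \cap \cC$ in $\cC$. By (b), $\cN \cap \Pi_\beta$ is then dense in $\Pi_\beta$. By (c), we get $\tau\beta \in \cS_U$ for arbitrarily small $\tau \neq 0$. Applying (b) to $\tau\beta$ gives $2\tau a \in \cN$ for these $\tau$, which proves the second assertion.

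By (d), we can choose $w \in \cN$ such that $e=2\beta_0(w)$ is non-zero. Then $e \in \cN$ by (b), and $e \perp w$. Moreover $w$ is not orthogonal to $\Pi_{\beta_0}$, so $e$ and $w$ are linearly independent. By (c), $\beta_1=e \wedge w$ belongs to $\cS_U$. Using (d) again, pick
\[ a \in \beta_0(\cN) \setminus \R e \qquad \text{and} \qquad a' \in \beta_1(\cN) \setminus \R e. \]
Then $\Pi_{\beta_0}=\R e+\R a$ and $\Pi_{\beta_1}=\R e+\R a'$. Since $w \in \Pi_{\beta_1}$ is not orthogonal to $\Pi_{\beta_0}$, we have $\langle a,a' \rangle \neq 0$.

Thus $R=\R a+\R a'+\R u$ is non-degenerate of signature $(2,1)$, and it is orthogonal to the isotropic vector $e$. There is a double covering $\SL_2(\R) \to \SO^0(R) \subset G$ which sends $u_+(\R)$ onto $\exp(\R\, a \wedge u)$ and $u_-(\R)$ onto $\exp(\R\, a' \wedge u)$. The abelian subalgebra $e \wedge R$ is a module over $\SL_2(\R)$ isomorphic to $V_2$, and its line fixed by $u_+(\R)$ is $\R\, e \wedge a=\R\beta_0$. We obtain a homomorphism $H_2 \to G$. By (d), and because $\exp(\beta_0) \in \Gamma$, it satisfies (U). Theorem \ref{criterion} finishes the proof.
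\end{proof}

Theorem \ref{main} settles the question of local spectral gap for all overgroups of the standard arithmetic lattices.

\begin{cor} \label{overgroups}
Let $n \geq 2$. Every countable non-discrete subgroup $\Gamma < \Sp_{2n}(\R)$ which contains $\Sp_{2n}(\Z)$ is dense and acts on $\Sp_{2n}(\R)$ with local spectral gap. Likewise, let $p,q \geq 2$ with $p+q \geq 5$, and let $\widetilde\Gamma < \rO(p,q)$ be a countable non-discrete subgroup which contains $\rO(p,q;\Z)$. Then $\Gamma=\widetilde\Gamma \cap \SO^0(p,q)$ is dense and acts on $\SO^0(p,q)$ with local spectral gap.
\end{cor}

\begin{proof}
The Lie algebra of the closure of $\Gamma$ is non-zero and is normalized by a lattice. By the Borel density theorem it is an ideal, so $\Gamma$ is dense. In the symplectic case, let $h$ act by $-1$ on the first standard hyperbolic plane and by $1$ on the others, and let $t$ be the integral transvection along the first basis vector. In the orthogonal case, we may assume that $p \geq 3$. Let $(\varepsilon_i)$ be the standard basis and let $h$ be the reflection along $\varepsilon_1$. Take $t=\exp(e \wedge f)$ with $e=\varepsilon_2+\varepsilon_{p+1}$ and $f=\varepsilon_3+\varepsilon_{p+2}$. In both cases, Theorem \ref{main} applies.
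\end{proof}

The known consequences of local spectral gap now become available for all these groups.

\begin{cor} \label{consequences}
Let $\Gamma < G$ be as in Theorem \ref{main}, \ref{split} or \ref{criterion}.
\begin{enumerate}
\item The action $\Gamma \curvearrowright G$ is strongly ergodic.
\item Every $\Gamma$-invariant finitely additive measure with values in $[0,\infty)$, defined on the measurable subsets of $G$ with compact closure, is a multiple of the Haar measure.
\item Suppose that $G$ has trivial center. Let $\Lambda$ be a countable dense subgroup of a connected Lie group $H$ with trivial center. Then $\Gamma \curvearrowright G$ and $\Lambda \curvearrowright H$ are orbit equivalent if and only if some topological isomorphism $G \to H$ maps $\Gamma$ onto $\Lambda$.
\end{enumerate}
\end{cor}

\begin{proof}
For countable dense subgroups, each of (1) and (2) is equivalent to local spectral gap, by \cite[Theorem 7.1 and Theorem D]{BISG17}. Item (3) holds for every strongly ergodic translation action, by \cite[Theorems A and 4.1]{Io17}; see also \cite[Corollary F]{BISG17}.
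\end{proof}

For example, let $x$ and $y$ be transcendental real numbers. The set of traces of $\SL_3(\Z[x])$ is $\Z[x]$. Up to an inner automorphism, a continuous automorphism of $\SL_3(\R)$ is either the identity or the inverse transpose, so it preserves the set of traces of any subgroup. Hence the translation actions of $\SL_3(\Z[x])$ and $\SL_3(\Z[y])$ on $\SL_3(\R)$ are orbit equivalent if and only if $\Z[x]=\Z[y]$, that is, if and only if $y \in \pm x+\Z$.

Our last statement separates Theorem \ref{main} from the algebraic case in two ways: the groups typically have no dense algebraic subgroup, and the gap is uniform on open sets of parameters. Let $G$, $t$ and $h$ be as in case (1) of the theorem. For $g=(g_1,g_2) \in G^2$, put $\Gamma_g=\langle t,h,g_1,g_2 \rangle$. Let $\Omega$ be the interior of the set of $g$ for which $\Gamma_g$ is dense. It is non-empty, since two elements close to $1$ whose logarithms generate $\mathfrak{g}$ generate a dense subgroup \cite[Theorem 2.1]{BrG03}.

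\begin{prop} \label{generic}
The action $\Gamma_g \curvearrowright G$ has local spectral gap for every $g \in \Omega$. Moreover:
\begin{enumerate}
\item For almost every $g \in G^2$, the function $\tr \circ \Ad$ takes at most two algebraic values on $\Gamma_g$. In particular, no dense subgroup of $\Gamma_g$ has algebraic entries in any basis of $\mathfrak{g}$.
\item Fix $B$. There is a dense open subset of $\Omega$ in which every point has a neighborhood where \eqref{gap} holds with a single constant $\kappa$ and a single finite set $S$ of words in $t,h,g_1,g_2$.
\end{enumerate}
\end{prop}

\begin{proof}
The first assertion is Theorem \ref{main}.

(1) For each word $w$ in $t,h,g_1,g_2$, the function $g \mapsto \tr \Ad(w(g))$ is real analytic on the connected manifold $G^2$. If it is not constant, it takes algebraic values only on a null set. If it is constant, then evaluating at $g=(1,1)$ shows that it equals $\tr\Ad(t^mh^i)=\tr\Ad(h^i)$ for some $m \in \Z$ and $i \in \{0,1\}$. There are countably many words, so the first claim follows. For the second, observe that $\tr \circ \Ad$ takes infinitely many values on any dense subgroup.

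(2) For fixed $F$, both sides of \eqref{gap} depend continuously on $g$. So for each finite set of words $S$ and each integer $\kappa$, the set of $g \in \Omega$ for which \eqref{gap} holds is closed in $\Omega$. These countably many sets cover $\Omega$. By Baire's theorem, the union of their interiors is dense.
\end{proof}

\end{document}
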